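\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{question}{Question}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\sT}{\mathscr T}
\newcommand{\sU}{\mathscr U}
\newcommand{\sW}{\mathscr W}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\NS}{NS}

\begin{document}

\title{Identifying the proper moduli spaces of rank $2$ sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct proper moduli spaces of rank $2$ torsion-free sheaves from combinatorial data, and show that on del Pezzo, K3 and abelian surfaces there are no others once the discriminant is large. In contrast with the case of curves, every smooth projective variety of Picard rank at least $2$ has such moduli spaces that are not projective.
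\end{abstract}

\maketitle

\section{Introduction}
Over a curve, semistability is necessary for obtaining a proper moduli space. Wei\ss mann and Zhang \cite{WZ} posed the problem of finding all open substacks of the stack of bundles that admit proper good moduli spaces, and showed that in rank $2$ these consist of semistable bundles. For curves of genus at least $2$, the problem was then solved in every rank by Fernandez Herrero, Wei\ss mann and Zhang \cite{FHWZ}: only the semistable locus occurs. In higher dimension semistability depends on a polarization, so the question becomes whether varying the stability condition accounts for all proper moduli spaces. We show that it does not, and for rank $2$ sheaves on surfaces we determine what does.

Let $X$ be a smooth projective complex variety of dimension at least $2$ with an ample class $H$. The \emph{class} of a sheaf consists of its rank, its first Chern class in $\NS(X)$ and its Hilbert polynomial. Fix a class $v$ of rank $2$, and let $\sT$ be the stack of torsion-free sheaves of class $v$. A \emph{line} in $E\in\sT$ is a saturated subsheaf of rank $1$. A \emph{type} is a class $w$ such that both $w$ and $w^*:=v-w$ are classes of torsion-free sheaves of rank $1$.

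\begin{defn}
Two types $w_1,w_2$ \emph{clash} if some $M\in\sT$ has torsion-free quotients $F_1,F_2$ of classes $w_1,w_2$ such that $M\to F_1\oplus F_2$ is injective but not surjective. A \emph{cut} is a set $A$ of types such that
\begin{itemize}
\item $w\in A$ or $w^*\in A$ for every type $w$, and
\item no two elements of $A$, distinct or not, clash.
\end{itemize}
It is \emph{bounded} if the degrees of its elements are bounded above. Let $\sU_A\subseteq\sT$ be the locus of sheaves all of whose lines have their type in $A$.
\end{defn}

For example, the types $w$ whose Hilbert polynomial satisfies $2P_w\le P_v$ form a bounded cut $A_H$, which gives the Gieseker semistable locus. A general cut is not defined by a linear inequality.

\begin{thmx}\label{A}
For every bounded cut $A$, the locus $\sU_A$ is an open substack of finite type, and it admits a proper good moduli space $U_A$.
\end{thmx}

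Our main result is a converse on surfaces. Write $\Delta=4c_2-c_1^2$ for the discriminant of $v$.

\begin{thmx}[Theorem \ref{class}, Propositions \ref{numerical} and \ref{scheme}]\label{B}
Let $X$ be a surface, and let $\sU\subseteq\sT$ be a non-empty open substack that admits a proper good moduli space.
\begin{enumerate}
\item Suppose that $X$ is a del Pezzo surface and $\Delta\ge4$, or that $X$ is a K3 surface, an abelian surface or of Picard rank $1$ and $\Delta\gg0$. Then $\sU=\sU_A$ for a unique bounded cut $A$.
\item For arbitrary $X$ there is $\varepsilon>0$ with the following property. If $\Delta\gg0$ and all members of $\sU$ satisfy $\mu_{\max}-\mu_{\min}\le\varepsilon\Delta$, then $\sU=\sU_A$ for a bounded cut $A$.
\end{enumerate}
In the del Pezzo and K3 cases of \textup{(1)}, the cuts are described explicitly by the effective classes in $\NS(X)$. In the del Pezzo case they are finite in number and every $U_A$ is a scheme.
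\end{thmx}

The idea is to study the limits in the moduli space of all families that degenerate to a direct sum $F\oplus G$. Each limit contains $F$ or $G$. By Zariski's connectedness theorem the same alternative holds for all limits and all pairs of a given type, and this defines the cut.

The generality of cuts is needed.

\begin{thmx}[Theorem \ref{exotic}]\label{C}
Suppose that $X$ has Picard rank $\rho\ge2$. Then there are classes $v$ and bounded cuts $A$ such that $U_A$ is not projective. If $X$ is a surface, then for every $c_1$ there is $a>0$ such that, for $\Delta\gg0$, at least $\exp(a\Delta^{(\rho-1)/2}\log\Delta)$ open substacks of $\sT$ have proper non-projective good moduli spaces.
\end{thmx}

These spaces are not GIT quotients. On del Pezzo surfaces they include smooth complete varieties. Combining Theorems \ref{B} and \ref{C}, we find exactly when the uniqueness known for curves persists on a surface.

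\begin{corx}\label{D}
Let $X$ be any surface and let $\Delta\gg0$. The Gieseker semistable locus is the only non-empty open substack of $\sT$ with a proper good moduli space if and only if, for every non-zero $\xi\in c_1+2\NS(X)$, one of $\pm\xi$ is effective.
\end{corx}

The condition holds when $\NS(X)$ is generated by an effective class, as for $\mathbf P^2$.

Theorem \ref{A} combines the existence criterion of \cite{AHLH} with Langton's elementary modifications \cite{Lan}. The cuts of \S\ref{s5} extend the semistability notions that Friedman and Qin \cite{FQ} attach to a single wall. The moduli spaces constructed there, and in \cite{EG,MW}, come from GIT and are projective. Proposition \ref{inside} adapts an argument of \cite{FHWZ}, which tests an extremal stratum against the reductivity of stabilizers. Cuts resemble the data that classify complete quotients by $\mathbf G_m$ and $\mathrm{SL}_2$ in \cite{BBS}, and crepant resolutions of hyperpolygon spaces in \cite{Hub}. Zhang \cite{Zha} proved that a stack of finite type has only finitely many open substacks with proper moduli spaces; the stack $\sT$ is not of finite type.

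Our proofs use that the lattices in a two-dimensional vector space form a tree. We do not treat higher rank, and leave the following open.

\begin{question}
On a del Pezzo surface, is an open substack of torsion-free sheaves of rank at least $3$ with a proper good moduli space determined by the classes of the subsheaves of its members?
\end{question}

We prove Theorem \ref{A} in \S\ref{s2} and the classification in \S\ref{s3}. In \S\ref{s4} we specialize to del Pezzo and K3 surfaces. Theorem \ref{C} and Corollary \ref{D} are proved in \S\ref{s5}.

\subsection*{Notation}
We work over $\mathbf C$ and put $c=c_1(v)$. Degrees, slopes and Hilbert polynomials refer to $H$, and polynomials are ordered by their values at large integers. A class in $\NS(X)$ is \emph{effective} if it contains a \emph{non-zero} effective divisor. The bound in $\Delta\gg0$ may depend on $X$, $H$ and $c$. A DVR $R$ has fraction field $K$, residue field $\kappa$ and uniformizer $\pi$.

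Membership in $\sU_A$ is tested on geometric fibres. A clash over an extension field gives one over $\mathbf C$, because the triples $(M,F_1,F_2)$ form a stack locally of finite type. A sheaf is \emph{split of type} $w$ if it is $F\oplus G$ with $F,G$ torsion-free of classes $w,w^*$.

We use the basic properties of good moduli spaces from \cite{Alp}. The moduli map is universally closed, each fibre over a $\mathbf C$-point has a unique closed point, and this point has a reductive stabilizer.

\section{Moduli spaces attached to cuts}\label{s2}
In this section we prove Theorem \ref{A} using the following criterion.

\begin{thm}[{\cite[Theorem A]{AHLH}}]\label{criterion}
An algebraic stack of finite type over $\mathbf C$ with affine diagonal has a separated good moduli space if and only if it is $\Theta$-reductive and S-complete. The moduli space is proper if and only if the stack also satisfies the existence part of the valuative criterion.
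\end{thm}

Fix a cut $A$. A type $w$ is \emph{neutral} if both $w$ and $w^*$ lie in $A$.

\begin{lem}\label{rule}
Let $G\subseteq E$ be a line such that $F=E/G$ has type $w\in A$. Let $F'\ne G$ be another line, of type $u$. Then either $F'\to F$ is an isomorphism, or $u\in A$ and $u^*\notin A$. In particular, split sheaves of neutral type lie in $\sU_A$.
\end{lem}
\begin{proof}
The map $E\to F\oplus E/F'$ is injective. It is surjective exactly when $F'\to F$ is. If it is not surjective, then $w$ and $u^*$ clash.
\end{proof}

\subsection{The tree of models}
A \emph{model} of $E_K\in\sT(K)$ is an extension to an object of $\sT(R)$. Let $O$ be the local ring of $X_R$ at the generic point of $X_\kappa$. By \cite[Proposition 6]{Lan}, taking stalks identifies the models with the $O$-lattices in the generic stalk of $E_K$. Thus the models up to scaling are the vertices of the Bruhat--Tits tree. The same result shows that a torsion-free sheaf of rank $1$ has a unique model up to scaling.

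The edges leaving a model $E$ correspond to the lines in $E_\kappa$. A path is therefore a sequence of models $E^0,E^1,\dots$ and lines $F_i\subseteq E^{i-1}_\kappa$, with
\[
G_i=E^{i-1}_\kappa/F_i,\qquad E^i=\ker(E^{i-1}\to G_i).
\]
There are exact sequences $0\to G_i\to E^i_\kappa\to F_i\to0$. The \emph{type} $u_i$ of the $i$-th edge is the class of $F_i$. The reverse edge corresponds to the line $G_i$ and has type $u_i^*$.

All our paths are without backtracking, which means $F_{i+1}\ne G_i$. So we have injections $F_{i+1}\to F_i$ and $G_i\to G_{i+1}$. For $n\ge1$ the image of $E^n_\kappa\to E^0_\kappa$ is the image of $F_n\to F_1$.

\begin{lem}\label{path}
Consider a path of length $n\ge1$ with $u_1\in A$. Then all $u_i$ lie in $A$. If moreover $u_n^*\in A$, then all maps $F_{i+1}\to F_i$ are isomorphisms, and $u_1=\dots=u_n$ is neutral.
\end{lem}
\begin{proof}
Apply Lemma \ref{rule} to $E^1_\kappa,E^2_\kappa,\dots$ in turn. At each step, either $F_{i+1}\to F_i$ is an isomorphism, or $u_{i+1}\in A$ and $u_{i+1}^*\notin A$. Once $u_i^*\notin A$, the same holds for all later edges.
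\end{proof}

A line $F_K\subseteq E_K$ determines a ray starting at any model $E$. Its first edge is the saturation of $(E\cap F_K)_\kappa$ in $E_\kappa$. The rays from different models eventually coincide.

\begin{lem}\label{ray}
All but finitely many edges of this ray have the type of $F_K$.
\end{lem}
\begin{proof}
Let $F_R,G_R$ be models of $F_K$ and $G_K=E_K/F_K$. We have $\Ext^1(G_K,F_K)=\Ext^1(G_R,F_R)\otimes K$, so some model of $E_K$ is an extension of $G_R$ by $F_R$. The next model on its ray is the preimage of $\pi G_R$, which is again such an extension.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Let $A$ be bounded. Then the types outside $A$ have degrees bounded below. We use two standard facts \cite[Lemma 1.7.9 and Theorem 3.3.7]{HL}. The sheaves in $\sT$ with $\mu_{\max}$ bounded above form a bounded family. The torsion-free quotients, of slope bounded above, of the members of a bounded family again form a bounded family.

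\smallskip
\textsc{Openness.} In a family of finite type, only finitely many types outside $A$ occur as types of lines. Hence the locus $\sU_A$ is constructible there. Let $E\in\sT(R)$ with $E_\kappa\in\sU_A$, and consider a line in the geometric generic fibre. After extending $R$, it is defined over $K$. The first edge of its ray has type in $A$, so the line has type in $A$ by Lemmas \ref{path} and \ref{ray}. Thus $\sU_A$ is stable under generization, hence open. It is of finite type because $\mu_{\max}$ is bounded on it.

\smallskip
The stack of all coherent sheaves is $\Theta$-reductive and S-complete; see \cite[\S7]{AHLH} and \cite[\S3]{WZ}. So in the next two steps we need only check that the closed point of the test stack maps to $\sU_A$.

\smallskip
\textsc{$\Theta$-reductivity.} A non-trivial test consists of $E\in\sU_A(R)$ and a line $F_K\subseteq E_K$ of neutral type $w$. The closed point maps to the graded sheaf of $(E\cap F_K)_\kappa\subseteq E_\kappa$. By Lemmas \ref{path} and \ref{ray}, the first edge of the ray has type $w$. Thus $(E\cap F_K)_\kappa$ has the same class as its saturation, and so is saturated. The graded sheaf is split of neutral type, and lies in $\sU_A$.

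\smallskip
\textsc{S-completeness.} A test consists of two models $E,E'\in\sU_A(R)$ of one sheaf. The closed point maps to the graded sheaf of the filtration of $E_\kappa$ by the images of $E\cap\pi^{-i}E'$. After rescaling $E'$, join the models by a path $E=E^0,\dots,E^n=E'$. We may assume $n\ge1$. Then $E\cap\pi^{-i}E'=E^{n-i}$ for $0\le i\le n$. Since $u_1,u_n^*\in A$, Lemma \ref{path} shows that the only intermediate step of the filtration is $F_1$, and that its type is neutral. Again the graded sheaf lies in $\sU_A$.

\smallskip
\textsc{Existence of limits.} We may assume that $R$ is complete and $\kappa$ is algebraically closed. Suppose that $E_K\in\sU_A(K)$ has no model in $\sU_A(R)$. Then we can follow edges of types $u_i\notin A$ indefinitely. There is no backtracking, because $u_i^*\in A$.

The Hilbert polynomials of the $F_i$ are non-increasing and their degrees are bounded below. So the sheaves $F_i\oplus G_i$ form a bounded family, and only finitely many types occur. After discarding an initial segment, all maps $F_{i+1}\to F_i$ are isomorphisms.

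Now we argue as Langton does. The sheaf $Q_n=E^0/E^n$ is killed by $\pi^n$, satisfies $Q_n/\pi Q_n=G_1$, and has generic stalk $O/\pi^n$. For $i<n$, the sheaf $\pi^iQ_n/\pi^{i+1}Q_n$ is a rank $1$ quotient of $G_1$, so it equals $G_1$. Hence $Q_n$ is flat over $R/\pi^n$. These quotients are compatible and define an $R$-point of the Quot scheme of $E^0$. Its special fibre is torsion-free, hence so is its generic fibre. Thus $E_K$ has a line of type $u_1\notin A$, a contradiction.

Theorem \ref{A} now follows from Theorem \ref{criterion}. \qed

\begin{rmk}\label{fibre}
By Lemma \ref{path}, the special fibres of two models in $\sU_A(R)$ of one sheaf are isomorphic, or both have a line of neutral type. A specialization between $\mathbf C$-points gives two such models, one of them constant. So a sheaf in $\sU_A(\mathbf C)$ without lines of neutral type is the only $\mathbf C$-point in its fibre over $U_A$.
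\end{rmk}

\section{Classification on surfaces}\label{s3}
In this section $X$ is a surface. We treat three cases together, each with its own value of a parameter $b$:
\begin{enumerate}
\item[(a)] $X$ is a del Pezzo surface, $\Delta\ge4$ and $b=\infty$;
\item[(b)] $X$ is a K3 surface, an abelian surface or of Picard rank $1$, $\Delta\gg0$ and $b=\infty$;
\item[(c)] $X$ is arbitrary, $\Delta\gg0$ and $b=\varepsilon\Delta$, where $\varepsilon>0$ is sufficiently small in terms of $X$ and $H$.
\end{enumerate}

\begin{thm}\label{class}
In each case, $A\mapsto\sU_A$ is a bijection between
\begin{itemize}
\item the bounded cuts $A$ with $\sU_A\neq\emptyset$ and $\deg w-\deg w^*\le b$ for all $w\in A$, and
\item the non-empty open substacks of $\sT$ that admit a proper good moduli space and whose members satisfy $\mu_{\max}-\mu_{\min}\le b$.
\end{itemize}
These stacks are normal and irreducible. In cases \textup{(b)} and \textup{(c)} the condition $\sU_A\ne\emptyset$ is automatic.
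\end{thm}

We first place all these open substacks inside one normal irreducible stack. Then we read off the cut from its split points.

\subsection{Types on a surface}
A torsion-free sheaf of rank $1$ has the form $L\otimes I_Z$. We record its class as $(\delta,l)$, where $\delta=c_1(L)$ and $l$ is the length of $Z$. Put
\[
\xi=2\delta-c,\qquad N=(\Delta+\xi^2)/4.
\]
Then $w=(\delta,l)$ is a type if and only if $0\le l\le N$, and in that case $w^*=(c-\delta,N-l)$. The pairs $(F,G)$ of classes $(w,w^*)$ are parametrized by a product $Z_w$ of two Picard varieties and two Hilbert schemes of points. It is an irreducible projective variety of dimension $2N+2q$, where $q=h^1(\cO_X)$. Riemann--Roch gives
\begin{equation}\label{e}
e(w):=-\chi(G,F)=N-\chi(\xi)=\tfrac14(\Delta-\xi^2+2\xi\cdot K_X)-\chi(\cO_X).
\end{equation}

We order the types by
\[
(\delta,l)<(\delta',l')\iff \delta'-\delta\text{ is effective, or }\delta=\delta'\text{ and }l>l'.
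\]
The involution $*$ reverses this order. We have $w<w'$ if and only if there is a non-surjective injection between some torsion-free sheaves of these classes. (If $\delta'-\delta$ is the class of a curve $D$, place the $l'$ points on $D$.)

If $w_1$ and $w_2$ clash, then $\ker(M\to F_1)$ is a proper subsheaf of $F_2$, so $w_1^*<w_2$. If $w^*<w$, then $w$ clashes with itself: for $G\subsetneq F$, use the map $F\oplus G\to F\oplus F$, $(f,g)\mapsto(f,f+g)$. Hence the cuts in Theorem \ref{class} are contained in
\[
B=\{w:\ w^*\not<w\text{ and }\xi\cdot H\le b\}.
\]
This set is downward closed, contains all types with $\xi\cdot H<0$, and contains $w$ or $w^*$ for every $w$.

Let $\sW\subseteq\sT$ be the locus of sheaves all of whose lines have type in $B$. It is open. Indeed, locally only finitely many types outside $B$ occur, and under specialization a line becomes a subsheaf whose saturation has the same or a larger type. If $F_1,F_2$ have types in $B$, then every $M\in\sT$ contained in $F_1\oplus F_2$ lies in $\sW$, since each line of $M$ embeds in $F_1$ or $F_2$.

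\subsection{The ambient stack}
The obstructions to deforming $E\in\sT$ lie in the trace-free part of $\Ext^2(E,E)$; see \cite[\S\S2.A and 4.5]{HL}. So every component of $\sT$ has dimension at least
\[
d=\Delta-4\chi(\cO_X)+p_g,
\]
and $\sT$ is a local complete intersection wherever it has dimension $d$.

Let $h(w)$ be the maximum of $h^0(K_X\otimes L^{-1})$ over the line bundles $L$ of class $\xi$. It bounds $\dim\Ext^2(G,F)$ on $Z_w$. So the stack of extensions $0\to F\to E\to G\to0$ with $(F,G)\in Z_w$ has dimension at most $2N+2q-2+e(w)+h(w)$. By \eqref{e}, the locus $\sT_w$ of sheaves with a line of type $w$ therefore satisfies
\begin{equation}\label{codim}
d-\dim\sT_w\ \ge\ e(w^*)-p_g-h(w).
\end{equation}
Call $w$ \emph{balanced} if neither $\xi$ nor $-\xi$ is effective. This holds whenever $w,w^*\in B$.

\begin{prop}\label{ambient}
If $\sW$ is non-empty, it is normal and irreducible. In cases \textup{(b)} and \textup{(c)} it is non-empty, and its generic point lies in $\sU_A$ for every cut $A\subseteq B$.
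\end{prop}
\begin{proof}
\textsc{Case} (a). Let $E\in\sW$, and let $L$ be a line bundle having negative degree on some nef class. A non-zero map $E\to E\otimes L$ has zero trace and determinant, so it is nilpotent. Its kernel is a line $F$, and it induces a non-zero map $E/F\to F\otimes L$. Thus $\xi+L$ is effective or zero, where $\xi$ belongs to the type $w\in B$ of $F$.

For $L=K_X$ this is impossible, because $-K_X$ is effective and $\xi$ is not. So $\Ext^2(E,E)=0$, and $\sW$ is smooth of dimension $d$.

Let $f$ be a line if $X=\mathbf P^2$, and a fibre of a conic bundle $X\to\mathbf P^1$ otherwise. The \emph{prioritary} sheaves, namely those with $\Ext^2(E,E(-f))=0$, form an irreducible open substack of $\sT$ by \cite{HiL,Wal}. It suffices to show that they are dense in $\sW$.

By Serre duality and the above, a non-prioritary $E\in\sW$ lies in some $\sT_w$ with $w\in B$ and $\xi+K_X+f$ effective or zero. On $\mathbf P^2$ this is impossible. Otherwise $\xi\cdot f\ge2$, so $w$ is balanced. Then $h(w)=0$ and $e(w^*)=N+h^1(-\xi)$. If $e(w^*)=0$, then $N=0$ and $\chi(-\xi)=0$, whence $\Delta=-\xi^2=2+\xi\cdot K_X$. But $-K_X\cdot(\xi+K_X+f)\ge0$ gives $\xi\cdot K_X\le2-K_X^2\le1$, contradicting $\Delta\ge4$. So $\dim\sT_w<d$ by \eqref{codim}, and the generic points of $\sW$ are prioritary.

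\smallskip
\textsc{Cases} (b) \textsc{and} (c). We claim that $\dim\sT_w\le d-2$ for every balanced $w$ with $|\xi\cdot H|\le b$.

In case (c), fix a smooth curve $C\in|mH|$ such that $C-K_X$ is linearly equivalent to a non-zero effective divisor. If $L$ has class $\pm\xi$, then $K_X\otimes L(-C)$ has no sections, since $w$ is balanced. Restricting to $C$ shows that $h(w)$ and $h(w^*)$ are $O(b+1)$. Since also $h^0(L)\le1$, we get
\[
\xi^2+2\chi(\cO_X)=\chi(\xi)+\chi(-\xi)\le O(b+1).
\]
Moreover $\xi^2\ge-\Delta$, so the Hodge index theorem gives $|\xi\cdot K_X|=O(b+\sqrt\Delta)$. The implied constants depend only on $X$ and $H$. The right side of \eqref{codim} is thus at least $\Delta/4-O(b+\sqrt\Delta)$, which proves the claim for small $\varepsilon$.

In Picard rank $1$, all classes of large degree are effective. So $|\xi\cdot H|$ is bounded on balanced types, and the same estimate applies. On a K3 or abelian surface, a balanced type has $h(w)\le1$, and $\xi^2\le0$ by Riemann--Roch. The claim follows again.

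For $\Delta\gg0$, the stack of slope stable sheaves is non-empty, normal and irreducible of dimension $d$; see \cite{GL,OG} and \cite[Theorems 9.3.3 and 9.4.3]{HL}. (These results fix the determinant, which we can vary by twisting with $\mathrm{Pic}^0(X)$.) This stack lies in $\sW$. Any other member of $\sW$ has a line with $0\le\xi\cdot H\le b$, and its type is balanced. So the complement of the stable locus in $\sW$ has dimension at most $d-2$. It follows that $\sW$ is irreducible of dimension $d$, a local complete intersection, and regular in codimension $1$. Hence it is normal.

Finally, if $w\in B\setminus A$, then $w^*\in B$. By the claim, the generic point of $\sW$ has no line of type $w$.
\end{proof}

\subsection{Reduction to the ambient stack}
For the rest of this section, let $\sU\subseteq\sT$ be a non-empty open substack whose members satisfy $\mu_{\max}-\mu_{\min}\le b$, and let $\phi:\sU\to U$ be a proper good moduli space. For $y\in U(\mathbf C)$, let $E_y$ be the closed point over $y$.

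\begin{lem}\label{summand}
The image of every endomorphism of $E_y$ is a direct summand.
\end{lem}
\begin{proof}
Since $\mathrm{Aut}(E_y)$ is reductive, the algebra $\mathrm{End}(E_y)$ is semisimple. So for every endomorphism $s$ there is $t$ with $sts=s$. Then $st$ is an idempotent with the same image as $s$.
\end{proof}

\begin{prop}\label{inside}
We have $\sU\subseteq\sW$.
\end{prop}
\begin{proof}
Suppose that a member of $\sU$ has a line of type $w$ with $w^*<w$. This inequality persists when $w$ increases. As $\sU$ is of finite type, we may take $w$ maximal among the types of lines in members of $\sU$.

Let $\mathscr Q\to\sU$ be the relative Quot scheme of quotients of class $w^*$. By maximality all these quotients are torsion-free. The stack $\mathscr Q$ is universally closed over $\mathbf C$, so its image $Z'\subseteq Z_w$ is closed. Let $Z^\circ\subseteq Z_w$ be the open set where $\Hom(G,F)=0$. Since $w^*<w$, we have $Z^\circ\ne Z_w$.

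We claim that $Z'\subseteq Z^\circ$. The fibre of $\mathscr Q$ over $(F,G)\in Z'$ has closed image in $\sU$, so some $E_y$ is an extension of $G$ by $F$. A non-zero map $G\to F$ would give an endomorphism of $E_y$ whose image is a proper rank $1$ subsheaf of $F$. This contradicts Lemma \ref{summand}.

In particular $Z'$ is not dense. As $\sU$ is open, it therefore contains no split sheaf of type $w$.

Next, $e(w)>0$. If $\Ext^2(G,F)$ vanishes on all of $Z_w$, this holds because a non-split extension exists at a point of $Z^\circ$. Otherwise $\xi\cdot H\le K_X\cdot H$, while $\xi$ is effective or zero. This is impossible in case (a). In the other cases it leaves finitely many $\xi$, and \eqref{e} gives $e(w)>0$ for $\Delta\gg0$.

So $\Ext^1(G,F)\ne0$ on all of $Z^\circ$. Over $Z^\circ$, the relative Ext complex is locally a complex of vector bundles in degrees $1$ and $2$. Hence the non-split extensions up to scalars form a scheme $P$, proper over $Z^\circ$, whose fibres are non-empty projective spaces. Thus $P$ is connected. The image of $\mathscr Q\to P$ is open because $\sU$ is open, and closed because $\mathscr Q$ is universally closed. It is therefore all of $P$. So $Z'=Z^\circ$ is dense, a contradiction.
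\end{proof}

\subsection{Limits at split sheaves}
Let $\Gamma\subseteq\sW\times U$ be the closure of the graph of $\phi$. Write $\Gamma_M\subseteq U$ for its fibre over $M\in\sW(\mathbf C)$. These fibres have the following properties.
\begin{enumerate}
\item[(i)] $\Gamma_M$ is non-empty and connected. It equals $\{\phi(M)\}$ if $M\in\sU$.
\item[(ii)] If $M$ specializes to $M'\in\sW(\mathbf C)$, then $\Gamma_M\subseteq\Gamma_{M'}$.
\item[(iii)] If $y\in\Gamma_M$, then $\Hom(M,E_y)\ne0$ and $\Hom(E_y,M)\ne0$.
\end{enumerate}
Indeed, $\Gamma\to\sW$ is proper and birational, and $\sW$ is normal. So (i) is Zariski's connectedness theorem on a smooth atlas. Property (ii) holds because $\Gamma$ is closed. Each condition in (iii) defines a closed subset of $\sW\times\sU$. Its image in $\sW\times U$ is closed and contains the graph, hence contains $\Gamma$. The condition passes to the closed point $E_y$ by semicontinuity.

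For a type with $w,w^*\in B$, let $\Gamma_w\subseteq Z_w\times U$ be the closed set of triples $(F,G,y)$ with $y\in\Gamma_{F\oplus G}$. It is connected by (i). By (iii) it is the union of
\[
\Gamma_w^+=\{\Hom(F,E_y)\ne0\}\quad\text{and}\quad\Gamma_w^-=\{\Hom(G,E_y)\ne0\}.
\]
Both subsets are closed, by the argument just given. Exchanging $F$ and $G$ identifies $\Gamma_w^-$ with $\Gamma_{w^*}^+$.

\begin{lem}\label{dichotomy}
If $\Gamma_w^+$ and $\Gamma_w^-$ are both non-empty, then $\sU$ contains every split sheaf of type $w$. In any case, each of $\Gamma_w^\pm$ is empty or equal to $\Gamma_w$.
\end{lem}
\begin{proof}
If one of the sets is empty, the other is $\Gamma_w$. Otherwise they meet, so there is a point $(F,G,y)$ at which both $F$ and $G$ embed in $E_y$. If the two images span a subsheaf of rank $2$, then $E_y\cong F\oplus G$, because the classes agree.

If not, both images lie in one line $F'$. By (iii) there is a non-zero map from $E_y$ to $F$ or to $G$. Composing it with the embedding gives a non-zero endomorphism with image in $F'$. By Lemma \ref{summand} this image equals $F'$ and is a direct summand. So $F'$ is isomorphic to $F$ or to $G$, and again $E_y$ is split of type $w$.

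Thus the pairs whose sum lies in $\sU$ form a dense open subset of $Z_w$. Any point of $Z_w$ is the special fibre of a pair $(F_R,G_R)$ whose generic fibre lies in this subset. After extending $R$, the sheaf $F_K\oplus G_K$ has a model in $\sU(R)$. By $\Theta$-reductivity, the graded sheaf of the filtration induced by $F_K$ on this model also lies in $\sU(R)$. Its summands are models of $F_K$ and $G_K$, so it is isomorphic to $F_R\oplus G_R$. Hence all split sheaves of type $w$ lie in $\sU$. Then (i) and semicontinuity give $\Gamma_w^+=\Gamma_w^-=\Gamma_w$.
\end{proof}

\subsection{Proof of Theorem \ref{class}}
By Theorem \ref{A} and Proposition \ref{ambient}, it remains to show that $\sU$ comes from exactly one bounded cut contained in $B$. Define
\[
A=\{w\in B:\ w^*\notin B\text{ or }\Gamma_w^+\ne\emptyset\}.
\]

\textsc{The set $A$ is a bounded cut.} It contains $w$ or $w^*$ for every $w$. An element of $A$ either has $\xi\cdot H\le0$ or is the class of a subsheaf of a member of $\sU$. So the degrees in $A$ are bounded above.

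Suppose that $w_1,w_2\in A$ clash by means of $M\subsetneq F_1\oplus F_2$, and let $G_i=\ker(M\to F_i)$. Then $M\in\sW$. Since $w_1^*<w_2$ and $w_2^*<w_1$, we have $w_1^*,w_2^*\in B$. Choose $y\in\Gamma_M$. As $M$ specializes to $F_i\oplus G_i$, property (ii) and Lemma \ref{dichotomy} show that both $F_i$ embed in $E_y$.

The two images cannot span a subsheaf of rank $2$, because $P_{F_1}+P_{F_2}>P_v$. So they lie in one line, of some type $u\ge w_1,w_2$. Then $u^*\le w_1^*<w_2\le u$, contradicting Proposition \ref{inside}.

\smallskip
\textsc{We have $\sU=\sU_A$.} Let $F$ be a line of type $w$ in $E\in\sU(\mathbf C)$, so that $w\in B$. If also $w^*\in B$, then $(F,E/F,\phi(E))\in\Gamma_w^+$ by (i) and (ii). In either case $w\in A$. Thus $\sU\subseteq\sU_A$.

Conversely, let $E\in\sU_A(\mathbf C)$. Since $\sW$ is irreducible, $E$ is the special fibre of a family over a DVR with generic fibre in $\sU$. After extending the DVR, this generic fibre has a second model, which lies in $\sU$. By Remark \ref{fibre}, either $E\in\sU$ or $E$ has a line of neutral type. In the latter case $E$ specializes to a split sheaf of that type, which lies in $\sU$ by Lemma \ref{dichotomy}. So $E\in\sU$ in both cases.

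\smallskip
\textsc{Uniqueness.} Let $A'\subseteq B$ be a bounded cut with $\sU_{A'}=\sU$, and suppose that $w\in A\setminus A'$. Then $w^*\in B$, and a split sheaf $F\oplus G$ of type $w$ lies in $\sW\setminus\sU$. As above, choose a model $E^0$ with special fibre $F\oplus G$ and a path from $E^0$ to a model $E^n\in\sU(R)$.

The first edge of this path is given by $F$. Otherwise we could continue the reversed path along the edge $F$, and Lemma \ref{path} for $A'$ would give $w\in A'$. So $G=G_1$ embeds in $G_n\subseteq E^n_\kappa$, and $\Gamma_w^-\ne\emptyset$. Also $\Gamma_w^+\ne\emptyset$, since $w\in A$. Lemma \ref{dichotomy} gives $F\oplus G\in\sU$, a contradiction. Hence $A\subseteq A'$.

If $w\in A'\setminus A$, then $w^*\in A\subseteq A'$. So the split sheaves of type $w$ lie in $\sU_{A'}=\sU_A$, which forces $w\in A$. Therefore $A=A'$. \qed

\section{Del Pezzo and K3 surfaces}\label{s4}
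In this section we make Theorem \ref{class} explicit, and show that on a del Pezzo surface it only produces schemes.

\subsection{Numerical description of cuts}
\begin{prop}\label{numerical}
Let $X$ be a del Pezzo surface with $\Delta\ge4$, or a K3 surface with $\Delta\gg0$. Let $A$ be a set of types containing $w$ or $w^*$ for every $w$. Then $A$ is a cut if and only if there are no $w_1,w_2\in A$ with $w_1^*<w_2$. On a del Pezzo surface there are finitely many cuts, and all of them are bounded.
\end{prop}
\begin{proof}
The condition is sufficient, since a clash implies $w_1^*<w_2$. Conversely, let $A$ be a cut, so that $A\subseteq B$.

If $l<N$, then $(\delta,l)$ clashes with $(\delta,l+1)^*$. To see this, take sheaves $F,G$ of these classes that are locally free at a point $p$, and let $M$ be the kernel of a map $F\oplus G\to\cO_p$ that is non-zero on both summands. Therefore
\begin{equation}\label{step}
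(\delta,l)\in A\text{ and }l<l'\le N\quad\Longrightarrow\quad(\delta,l')\in A\text{ and }(\delta,l')^*\notin A.
\end{equation}

Suppose that $w_i=(\delta_i,l_i)\in A$ satisfy $w_1^*<w_2$. By \eqref{step} the class $D=\delta_1+\delta_2-c$ is non-zero, hence effective. Choose such a pair with $D\cdot H$ minimal. By \eqref{step} we may assume $l_i=N_i$, and by symmetry $N_2\ge N_1$. The four types $w_i,w_i^*$ lie in $B$, so they are balanced. Put $\theta=\delta_2-\delta_1$. Then
\[
\xi_1=D-\theta,\qquad \xi_2=D+\theta,\qquad \theta\cdot D=N_2-N_1\ge0.
\]
Neither $\theta$ nor $-\theta$ is effective or zero, because $\xi_1$ and $\xi_2$ are not effective. As $-K_X$ is effective or zero, we get $h^1(\theta)=-\chi(\theta)$.

Let $G_i$ be the line bundle of class $c-\delta_i$; it has type $w_i^*$. Let $F_1=I_Z(\delta_1)$, where $Z$ consists of $N_1$ distinct points on a curve in $|D|$. Consider the composition map
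\begin{equation}\label{pairing}
\Hom(G_2,F_1)\times\Ext^1(F_1,G_1)\to\Ext^1(G_2,G_1)=H^1(\theta).
\end{equation}
The first factor is $H^0(I_Z(D))$. It is non-zero and has dimension at least $\chi(D)-N_1$. The second factor has dimension at least $e(w_1^*)=N_1-\chi(\theta-D)$.

The second factor is also non-zero. Otherwise the subsheaf $F_1\subseteq F_1\oplus G_1$ would extend to all small deformations of $F_1\oplus G_1$. Since $\sW$ is irreducible and Quot schemes are proper, every member of $\sW$ would then have a subsheaf of class $w_1$. This fails for split sheaves of type $w_2$, because neither $\theta$ nor $-D$ is effective or zero.

The sum of the dimensions of the two factors in \eqref{pairing} exceeds the dimension of the target by at least
\[
\chi(D)-\chi(\theta-D)+\chi(\theta)=\chi(\cO_X)+\theta\cdot D-K_X\cdot D\ge2.
\]
So the projectivized kernel of the induced linear map on the tensor product meets the Segre variety (this is Hopf's lemma). We obtain a non-split extension $0\to G_1\to M\to F_1\to0$ and a non-zero map $G_2\to F_1$ that lifts to $M$.

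Let $u$ be the type of the saturation of this lift. As the extension does not split, Lemma \ref{rule} gives $u\in A$ and $u^*\notin A$. Hence $w_2^*<u<w_1$. Since $l_1=N_1$, the class $\delta_1-c_1(u)$ is effective. The pair $(u,w_2)$ now contradicts the minimality of $D\cdot H$.

Finally, let $X$ be a del Pezzo surface. Types with $w^*\notin B$ belong to every cut and have $\xi\cdot H\le0$. The other types in $B$ are balanced. If such a type has $\xi\ne0$, then $\chi(\pm\xi)\le0$, so $|\xi\cdot K_X|\le-\xi^2\le\Delta$. By the Hodge index theorem there are only finitely many of them.
\end{proof}

\subsection{Schematic moduli spaces}
For $\beta\in\NS(X)_{\mathbf Q}$ and an ample class $H'$, twisted semistability is defined by the polynomial $\chi(E(\beta+nH'))$. The twisted semistable locus has a projective good moduli space \cite{MW}.

\begin{prop}\label{scheme}
Let $X$ be a del Pezzo surface and let $A$ be a bounded cut. Then $U_A$ is covered by open subsets of moduli spaces of twisted semistable sheaves. In particular, it is a scheme.
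\end{prop}
\begin{proof}
We first show that a closed point $E\in\sU_A$ is polystable for some $(H',\beta)$. Suppose that all lines of $E$ have $\xi\cdot H<0$ or $\xi=0$. Those with $\xi=0$ have $2l\ge N$. If equality holds, the type is neutral, and $E$ is split because it is closed. So $E$ is Gieseker polystable.

Otherwise $E$ has a line $F$ of type $(\delta,l)$ with $\xi\ne0$ and $\xi\cdot H\ge0$. The class $\xi$ is not effective. On a del Pezzo surface every non-zero pseudo-effective integral class is effective: subtract $(-1)$-curves meeting it negatively until it is nef, and apply Riemann--Roch. So $\xi$ is negative on some ample class, and hence $\xi\cdot H'=0$ for some ample $H'$. For $G=E/F$ we have
\[
\chi(F(\beta+nH'))-\chi(G(\beta+nH'))=\xi\cdot\bigl(\beta+\tfrac12(c-K_X)\bigr)-(2l-N).
\]
This takes any rational value as $\beta$ varies. If $E=F\oplus G$, choose the value $0$; then $E$ is polystable. Otherwise choose the value $-1$. Every line other than $F$ is then isomorphic to a proper subsheaf of $G$, so $E$ is stable.

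Let $\sU'\to U'$ be the resulting semistable locus with its moduli space. The point $E$ is closed in both $\sU_A$ and $\sU'$. So there is an open neighbourhood $\mathscr V_1\subseteq\sU_A\cap\sU'$ of $E$ that is a preimage from $U_A$, and one $\mathscr V_2\subseteq\mathscr V_1$ that is a preimage from $U'$. Two points of $\mathscr V_1$ with the same image in $U_A$ have a common specialization in $\mathscr V_1$, hence the same image in $U'$. Thus $\mathscr V_2$ is also a preimage from $U_A$. Its moduli space is open in both $U_A$ and $U'$.
\end{proof}

\section{Non-projective moduli spaces}\label{s5}
In this section $X$ has any dimension at least $2$. Until the proof of Corollary \ref{D}, we assume that $\rho\ge2$ and that some class in $c+2\NS(X)$ has degree $0$.

The second assumption holds for $c=0$. On a surface it holds for every $c$ and a suitable $H$. Indeed, the directions of $c+2\NS(X)$ are dense in $\NS(X)_{\mathbf R}$, so some non-zero class in this set has an orthogonal hyperplane that meets the ample cone.

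\begin{thm}\label{exotic}
There is a polynomial $P_0$ such that, for each $m\ge4$, the class $v=(2,c,P_0-m)$ has a bounded cut $A$ for which $U_A$ carries a non-zero effective $1$-cycle that is numerically trivial. In particular, $U_A$ is not projective.

If $X$ is a surface and $\Delta\gg0$, there are at least $\exp(a\Delta^{(\rho-1)/2}\log\Delta)$ such substacks $\sU_A$, where $a>0$ is independent of $\Delta$. If moreover $X$ is a del Pezzo surface and $c\notin2\NS(X)$, the spaces $U_A$ constructed below are smooth complete varieties.
\end{thm}

\subsection{Construction of the cuts}
Let $I$ be the set of $\delta\in\NS(X)$ such that $2\delta-c$ is non-zero of degree $0$. Choose $I^+\subseteq I$ containing exactly one element of each pair $\{\delta,c-\delta\}$, and a polynomial $\tau_\delta$ for each $\delta\in I^+$. Let $A$ consist of the types with first Chern class $\delta$ and Hilbert polynomial $P$ that satisfy one of the following:
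\begin{itemize}
\item $\deg(2\delta-c)<0$;
\item $\delta\in I^+$ and $P\le\tau_\delta$;
\item $c-\delta\in I^+$ and $P<P_v-\tau_{c-\delta}$;
\item $2\delta=c$ and $2P\le P_v$.
\end{itemize}

\begin{lem}
The set $A$ is a bounded cut. Its neutral types are those with $w=w^*$.
\end{lem}
\begin{proof}
Only the absence of clashes needs proof. If $w_1,w_2\in A$ clash, a sheaf of class $w_1^*$ embeds properly in one of class $w_2$. Since $\deg w_1^*\ge\frac12\deg v\ge\deg w_2$, the cokernel is supported in codimension at least $2$. So $\delta_1+\delta_2=c$ and $P_{w_1}+P_{w_2}>P_v$. The definition of $A$ excludes this.
\end{proof}

The polynomials $\tau_\delta$ can be chosen independently. We will see that an ample line bundle on $U_A$ imposes a linear constraint on them.

\subsection{A family of sheaves}
Choose a non-torsion class $\eta$ of degree $0$, and $\delta_0$ with $\deg(2\delta_0-c)=0$. After adding a large multiple of $\eta$ to $\delta_0$, we can choose $I^+$ to contain $\delta_0$ and $\delta_0\pm\eta$.

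Write $\eta=C-C'$ with $C,C'$ very ample. Take distinct smooth connected divisors $D_1,D_2\in|C|$ and $D_3,D_4\in|C'|$. Let $L,L'$ be line bundles of classes $\delta_0-C-C'$ and $c-\delta_0-C-C'$. Put $T_j=\cO_{D_j}(-nH)$, with $n$ so large that there are non-zero classes
\[
e_j\in\Ext^1(T_j,L)=H^0(D_j,L(D_j+nH)),\qquad e_j'\in\Ext^1(T_j,L').
\]
Let $P_0$ be the Hilbert polynomial of $L\oplus L'\oplus\bigoplus_jT_j$. Finally, choose distinct points $p_5,\dots,p_{m+4}$ outside the divisors, and trivialize $L$ and $L'$ at these points.

Let $z=([\alpha_j:\beta_j])_j$ be a point of $Q=(\mathbf P^1)^{m+4}$. Let $\widetilde E_z$ be the extension of $\bigoplus_{j\le4}T_j$ by $L\oplus L'$ with class $(\alpha_je_j,\beta_je_j')_j$. It is torsion-free, because the $T_j$ are pure and the extension is non-split at the generic point of each $D_j$. Let $E_z\subseteq\widetilde E_z$ consist of the sections whose value at $p_j$ is a multiple of $(\alpha_j,\beta_j)$ for all $j\ge5$.

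The sheaves $E_z$ form a flat family of class $v$ over $Q$. Scaling $L$ shows that their isomorphism classes are invariant under the action $t\cdot[\alpha_j:\beta_j]=[t\alpha_j:\beta_j]$ of $\mathbf G_m$.

The fixed points are indexed by subsets $S\subseteq\{1,\dots,m+4\}$: the point $z_S$ has coordinate $[1:0]$ for $j\in S$ and $[0:1]$ otherwise. Its sheaf splits as $F_S\oplus G_S$, where $F_S$ agrees generically with $L$ and $G_S$ with $L'$. Consider
\[
S_1=\{1,2,5,6\},\quad S_2=\{3,4,5,6\},\quad S_3=\{1,3,5,6\},\quad S_4=\{2,4,5,6\},
\]
and let $w_i$ be the class of $F_{S_i}$. The first Chern classes of $w_1,w_2,w_3$ are $\delta_0+\eta$, $\delta_0-\eta$, $\delta_0$, and $w_4=w_3$. Set
\begin{equation}\label{tau}
\tau_{\delta_0+\eta}=P_{w_1},\qquad\tau_{\delta_0-\eta}=P_{w_2},\qquad\tau_{\delta_0}=P_{w_3}-1,
\end{equation}
and choose the other $\tau_\delta$ arbitrarily.

For $i=1,2$, let $V_i\cong\mathbf A^2$ be the plane through $z_{S_i}$ obtained by varying the coordinates $[\alpha_7:1]$ and $[\alpha_8:1]$. For $i=3,4$, vary $[1:\beta_5]$ and $[1:\beta_6]$ instead. Then $\mathbf G_m$ acts with weight $1$ on $V_1,V_2$ and with weight $-1$ on $V_3,V_4$.

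\begin{lem}\label{curves}
The family maps $V_i\setminus\{0\}$ into $\sU_A$, and induces a non-constant morphism $\gamma_i:\mathbf P^1\to U_A$.
\end{lem}
\begin{proof}
Let $i\in\{1,2\}$, and write $F=F_{S_i}$, $G=G_{S_i}$ and $F^+=F_{S_i\cup\{7,8\}}$. For $z=(\alpha_7,\alpha_8)\in V_i$, the sheaf $E_z$ is the pullback of
\[
0\to F\to F^+\to\cO_{p_7}\oplus\cO_{p_8}\to0
\]
along $(\alpha_7,\alpha_8):G\to\cO_{p_7}\oplus\cO_{p_8}$. We have $\Hom(G,F^+)=\Hom(F,G)=0$, since source and target have equal degrees and different first Chern classes. The first vanishing shows that $V_i\to\Ext^1(G,F)$ is injective. The second shows that non-proportional $z$ give non-isomorphic sheaves.

Let $z\ne0$. The line $F$ has type $w_i\in A$. Any other line embeds properly in $G$. So it has smaller degree than $G$, or the same first Chern class and a smaller Hilbert polynomial. By \eqref{tau} its type lies in $A$. None of these types is neutral, so Remark \ref{fibre} shows that $\gamma_i$ is non-constant.

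For $i\in\{3,4\}$, exchange the roles of $F$ and $G$. Here $w_3^*\in A$, and a proper subsheaf of $F$ has Hilbert polynomial at most $P_{w_3}-1=\tau_{\delta_0}$.
\end{proof}

\subsection{Proof of Theorem \ref{exotic}}
Let $\mathcal L$ be a line bundle on $U_A$. Its pullback to the open set $\{z\in Q:E_z\in\sU_A\}$ is $\mathbf G_m$-equivariant. As $Q$ is smooth, it extends to an equivariant line bundle on $Q$.

Such a bundle is a tensor product of equivariant line bundles from the factors $\mathbf P^1$. So its weight at $z_S$ has the form $\lambda(S)=a_0+\sum_{j\in S}a_j$. On $V_i$ the bundle is determined by its weight at the origin. With a suitable sign convention for weights, the degree of $\gamma_i^*\mathcal L$ is therefore $\lambda(S_i)$ for $i=1,2$ and $-\lambda(S_i)$ for $i=3,4$. Hence
\[
\sum_{i=1}^4\deg\gamma_i^*\mathcal L=\lambda(S_1)+\lambda(S_2)-\lambda(S_3)-\lambda(S_4)=0.
\]
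By Lemma \ref{curves}, the cycle $\sum_i\gamma_{i*}[\mathbf P^1]$ is as required.

Now let $X$ be a surface. As $m$ grows, we obtain all large discriminants compatible with $c$. The intersection form on $H^\perp$ is negative definite of rank $\rho-1$. So the number of $\delta\in I^+$ with $-\xi^2\le\Delta/2$ is at least a constant times $\Delta^{(\rho-1)/2}$. Each such $\delta$ has $N\ge\Delta/8$. Apart from the three classes in \eqref{tau}, each therefore allows at least $\Delta/8$ choices of $\tau_\delta$ that give different cuts. By case (c) of Theorem \ref{class}, different cuts give different substacks. This proves the lower bound.

Finally, let $X$ be a del Pezzo surface and $c\notin2\NS(X)$. There are no neutral types, so all members of $\sU_A(\mathbf C)$ are closed and indecomposable. By Lemma \ref{summand} they are simple. Thus the smooth irreducible stack $\sU_A$ is a $\mathbf G_m$-gerbe over $U_A$, and $U_A$ is smooth. It is a scheme by Proposition \ref{scheme}. \qed

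\subsection{Proof of Corollary \ref{D}}
If $\rho\ge2$, both statements fail. Indeed, some non-zero $\xi\in c+2\NS(X)$ is orthogonal to an ample class, and Theorem \ref{exotic} applies with that polarization. So assume $\rho=1$. By case (b) of Theorem \ref{class}, we must decide whether $A_H$ is the only bounded cut.

Suppose that one of $\pm\xi$ is effective for every non-zero $\xi\in c+2\NS(X)$. Then every type is comparable with its dual. So $B=\{w:w\le w^*\}$, and this is the only cut.

Otherwise choose $\xi=2\delta-c\ne0$ with $\xi\cdot H\ge0$ such that neither of $\pm\xi$ is effective. For $\Delta\gg0$, the type $w=(\delta,0)$ lies outside $A_H$ and is incomparable with $w^*$. Put
\[
A=\{u:u\le w\}\cup\{u\in A_H:u^*\not\le w\}.
\]
This set contains $u$ or $u^*$ for every $u$. Suppose that $u_1,u_2\in A$ satisfy $u_1^*<u_2$. They cannot both lie in $A_H$, so by symmetry we may assume $u_2\le w$. Then $u_1^*\le w$, which forces $u_1\le w$. Hence $w^*\le u_1^*<w$, a contradiction. Thus $A$ is a bounded cut different from $A_H$. \qed

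\end{document}
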